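\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Hc}{\widehat{\mathbb{H}}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

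\title{The sharp volume bound for maximal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a maximal representation of a surface group of genus $g$ into $\SO_0(2,3)$ has volume at most $\frac{8\pi^2}{3}(g-1)$, with equality exactly for Hitchin representations. For every $q\geq 3$, we prove that the volume of a maximal representation into $\SO_0(2,q+1)$ is less than $(g-1)$ times the volume of the unit $(q+2)$-sphere. Both results come from a Gau\ss--Bonnet formula for the convex core whose terms are all non-negative.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ and let $\Gamma=\pi_1(\Sigma)$. Hitchin representations (see \cite{Hit92} and \cite{Lab06}) and maximal representations (see \cite{BIW10}) are the two classical generalisations of the holonomies of hyperbolic structures on $\Sigma$. Both notions make sense in $\SO_0(2,3)$, where the Hitchin representations form one of the many connected components of maximal representations (see \cite{Got01}).

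A maximal representation $\rho:\Gamma\to\SO_0(2,q+1)$ acts on the pseudo-hyperbolic space $\Hy^{2,q}$. By Danciger--Gu\'eritaud--Kassel \cite{DGK18}, the action on the convex hull $C$ of its limit set is proper and cocompact. The \emph{volume} of $\rho$ is the $(q+2)$-dimensional volume
\[\Vol(\rho)=\Vol(C/\Gamma).\]
For $q=1$, Bonsante--Seppi--Tamburelli \cite{BST17} showed that it is unbounded in each genus. For $q=2$, Lemistre \cite{Lem26} proved that $\Vol(\rho)\leq c\,g$, and that $\Vol(\rho)\geq c'g$ if $\rho$ is Hitchin. The positive constants $c,c'$ rely on compactness arguments and are not explicit. To our knowledge this is the best previous result, and no such upper bound was known for $q\geq3$. We determine the optimal bound for $q=2$, together with the representations attaining it.

\begin{theoremL}\label{thm:A}
Every maximal representation $\rho:\Gamma\to\SO_0(2,3)$ satisfies
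\[\Vol(\rho)\leq\frac{8\pi^2}{3}\,(g-1).\]
Equality holds if, and only if, $\rho$ is a Hitchin representation.
\end{theoremL}

In particular, the volume is constant on the Hitchin component. Denote by $\sigma_k$ the volume of the unit sphere $\mathbb S^k$, so that $\sigma_4=\frac{8\pi^2}{3}$. The inequality extends to all higher dimensions, which leaves $q=1$ as the only unbounded case.

\begin{theoremL}\label{thm:B}
For $q\geq3$, every maximal representation $\rho:\Gamma\to\SO_0(2,q+1)$ satisfies
\[\Vol(\rho)<\sigma_{q+2}\,(g-1).\]
\end{theoremL}

The order of growth in $g$ is optimal: take a Zariski dense maximal representation in genus $2$ (see \cite{BIW10}) and pass to finite covers. We do not determine the optimal constant for $q\geq3$.

Both theorems rest on an identity. In Section \ref{sec:measures} we define the \emph{intrinsic volumes} $v_k(\rho)\geq0$ of the convex core, for $2\leq k\leq q+2$. The last one is $v_{q+2}(\rho)=\Vol(\rho)/\sigma_{q+2}$.

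\begin{theoremL}\label{thm:C}
For $q\geq2$, every maximal representation $\rho:\Gamma\to\SO_0(2,q+1)$ satisfies
\[\sum_{2\leq k\leq q+2,\ k\text{ even}}v_k(\rho)=g-1.\]
\end{theoremL}

Theorem \ref{thm:C} is an analogue of the Gau\ss--Bonnet formula for spherical convex bodies (see \cite[Section 6.5]{SW08}). Curvature measures and a Chern--Gau\ss--Bonnet theorem exist in every signature by the work of Bernig--Faifman--Solanes \cite{BFS22}, but their terms have no sign in general. Our proof is direct. It uses normal cycles (see \cite{Zah86}), and the integration of the volume form along timelike spheres, an idea used by Tholozan \cite{Tho15} for compact quotients of $\Hy^{p,q}$.

\textbf{Strategy of the proof.}
We approximate $C$ by ideal polytopes with vertices in the limit set. Their faces of dimension at least $2$ have a negative definite orthogonal, hence ordinary external angles. This is the source of positivity. We then integrate a closed form over the normal cycle of $C$, which is homologous to the unit normal bundle of the invariant maximal surface. This proves Theorem \ref{thm:C}, and the upper bound when $q$ is even. When $q$ is odd, we show that $v_{q+2}\leq v_{q+1}$ by projecting each point to a nearest facet. Finally, for $q=2$, equality means $v_2=0$. This holds for Hitchin representations because their limit curve has isotropic tangent lines. Conversely, if $v_2=0$, then $\partial C$ satisfies a wave inequality which forces it to be ruled by geodesics, and its topology identifies the component of $\rho$.

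\textbf{Organisation.}
Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:GB} proves Theorem \ref{thm:C} and Section \ref{sec:upper} the upper bounds. Section \ref{sec:equality} treats the case of equality and completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Maximal representations and pseudo-hyperbolic space}

Let $q\geq2$ and let $V=\R^{2,q+1}$, with bilinear form $\scal{\cdot}{\cdot}$ and quadratic form $Q$. The quadric $\Hc=\{Q=-1\}$ is a double cover of $\Hy^{2,q}$, with volume form $\vol_z=\det(z,\cdot,\dots,\cdot)$. A vector $z$ is \emph{timelike} if $Q(z)<0$. On a definite subspace, $a\cdot b$ and $|a|$ refer to the Euclidean structure $\pm\scal{\cdot}{\cdot}$. We use the following known facts, also recalled in \cite[Section 1]{Lem26}.

\begin{theorem}\label{thm:known}
Let $\rho:\Gamma\to\SO_0(2,q+1)$ be maximal.
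\begin{enumerate}
\item \cite{BILW05,CTT19} There is a unique equivariant embedding of the circle $\partial\Gamma$ into the space of isotropic lines. Any three distinct points of its image span a subspace of signature $(2,1)$. The image has two lifts $\pm\Lambda$ to the space of half-lines in which distinct points have negative scalar product.
\item \cite{DGK18} The action of $\Gamma$ on the convex hull of this image in $\Hy^{2,q}$ is proper and cocompact.
\item \cite{CTT19} This convex hull contains an equivariantly embedded copy $S$ of $\widetilde\Sigma$ which is spacelike and maximal, that is, of zero mean curvature.
\item \cite[Section 5]{LT23} The curvature $K$ of $S$ is negative. (One has $K\leq0$, and $S$ would be flat if $K$ vanished at one point.)
\item \cite{Got01,CTT19} For $q=2$, the representation $\rho$ is Hitchin if, and only if, the normal bundle of $S/\Gamma$ is orientable with Euler number $\pm(4g-4)$.
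\end{enumerate}
\end{theorem}

A subgroup of index at most $2$ of $\Gamma$ preserves $\Lambda$. Volumes and $g-1$ are multiplicative under covers, so \emph{we assume that $\Gamma$ preserves $\Lambda$}; we return to this point at the end of Section \ref{sec:converse}. We lift $C$ and $S$ accordingly to $\Hc$. The normal bundle of $S/\Gamma$ is then orientable.

Fix $x_0\in S$ and identify half-lines with points of the affine chart $A=\{z\mid\scal{z}{x_0}=-1\}$. In this chart the convex hull $\Cb$ of $\Lambda$ is compact, and $C=\Cb\setminus\Lambda$. A \emph{chord} is a segment with endpoints in $\Lambda$. We have $\scal{y}{v}<0$ for $y\in C$ and $v\in\Lambda$.

Each $x\in S$ gives an orthogonal decomposition $V=T_x\oplus\R x\oplus N_x$, where $T_x$ and $N_x$ are the tangent and normal spaces of $S$. The subspace $W_x=\R x\oplus N_x$ is negative definite. Write the points of $\Lambda$ as $u+\varphi$, with $u\in T_x$ and $\varphi\in W_x$ unit vectors. Distinct points satisfy $u\cdot u'<\varphi\cdot\varphi'$. Hence $\Lambda$ is the graph of a $1$-Lipschitz map $u\mapsto\varphi(u)$, defined on the whole unit circle of $T_x$.

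\begin{lemma}\label{lem:timelike}
Let $y\in C$ and $\eta\neq0$ satisfy $\scal{\eta}{y}=0$ and $\scal{\eta}{\cdot}\geq0$ on $\Lambda$. Then $\eta$ is timelike.
\end{lemma}
\begin{proof}
Write $\eta=a+w\in T_x\oplus W_x$. We may assume $a\neq0$. Let $u=-a/|a|$ and $v=u+\varphi(u)$. Then $0\leq\scal{\eta}{v}=-|a|-w\cdot\varphi(u)\leq|w|-|a|$. If $|w|=|a|$, then $\eta=-|a|v$, which is not orthogonal to $y$. Hence $|w|>|a|$.
\end{proof}

\subsection{Normal slices}

For $n\in N_x$, define the symmetric traceless endomorphism $B_n$ of $T_x$ by $\scal{B_na}{b}=\scal{\II(a,b)}{n}$, and let $\pm\lambda(n)$ be its eigenvalues, with $\lambda(n)\geq0$. The Gau\ss\ equation says that the non-negative quadratic form $\lambda^2$ on $N_x$ has trace $1+K$. In particular
\begin{equation}\label{eq:gauss}
\lambda(n)^2\leq(1+K)|n|^2.
\end{equation}
For $z\in V$, let $f_z=-\scal{z}{\cdot}$ on $S$. Then $z=f_z(x)x+z^T+z^N$ and
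\begin{equation}\label{eq:hess}
\nabla f_z=-z^T,\qquad\Hess f_z=f_z\,\mathrm{Id}-B_{z^N}.
\end{equation}

The open set $\Omega=\{y\in\Hc\mid\scal{y}{v}<0\text{ for all }v\in\Lambda\}$ contains $C$. Since $S$ accumulates only on $\Lambda$, the function $f_y$ tends to $+\infty$ at infinity of $S$, locally uniformly in $y\in\Omega$. The set of its minima is therefore compact, locally bounded in $y$ and equivariant. It follows that $\Gamma$ acts properly and freely on $\Omega$.

The first part of the next proof is the gradient estimate for horofunctions of \cite{LT23}, in the cocompact case.

\begin{lemma}\label{lem:slices}
For each $y\in C$ there is a unique $x=p(y)\in S$ such that $y\in W_x$. The map $p$ is continuous and equivariant.
\end{lemma}
\begin{proof}
For $(x,v)\in S\times\Lambda$ set $\nu=v^N/f_v$ and $b=\log f_v$. Since $Q(v)=0$, we have $|\nabla b|^2=1+|\nu|^2$. This function attains its maximum on the compact space $(S\times\Lambda)/\Gamma$. At a maximum, \eqref{eq:hess} gives
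\[0=(\Hess b)\nabla b=(1-|\nabla b|^2)\nabla b-B_\nu\nabla b.\]
Thus $\lambda(\nu)=|\nu|^2$ there, and $|\nu|\leq1$ by \eqref{eq:gauss}. So $|v^N|\leq f_v$ everywhere. By convexity, $|y^N|\leq f_y$ for $y\in C$.

As $K<0$, formulas \eqref{eq:gauss} and \eqref{eq:hess} show that $\Hess f_y$ is positive definite. The proper function $f_y$ therefore has a unique critical point, which depends continuously on $y$. Finally, $x$ is critical exactly when $y\in W_x$.
\end{proof}

Up to a positive factor, the points of $p^{-1}(x)$ are the $x+n$, for $n$ in a compact convex set $C_x\subset N_x$ containing $0$.

\subsection{Normal cycles}\label{sec:normal}

Endow $V$ with the Euclidean structure for which $T_{x_0}$ and $W_{x_0}$ are orthogonal and keep their norms. Let $\vec A$ be the direction of $A$, and define $L:V\to\vec A$ by $\scal{\eta}{a}=-L\eta\cdot a$ for $a\in\vec A$. The \emph{normal cycle} of a compact convex set $P\subset A$ is
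\[\NC(P)=\{(y,\eta)\in P\times(V\setminus0)/\R_{>0}\mid\scal{\eta}{y}=0,\ \scal{\eta}{\cdot}\geq0\text{ on }P\}.\]
Here $L\eta$ is a Euclidean outer normal of $P$ at $y$. The map $(y,\eta)\mapsto y+L\eta/|L\eta|$ is a bi-Lipschitz homeomorphism onto the boundary of the $1$-neighbourhood of $P$. So $\NC(P)$ is a Lipschitz sphere of dimension $q+1$, which we orient by $\det(y,L\eta,\cdot,\dots,\cdot)$.

An \emph{exhaustion} is a sequence $(P_j)$ of convex hulls of increasing finite subsets of $\Lambda$ with dense union. Parametrise the boundaries of the $1$-neighbourhoods radially, from a point of $P_1$. We obtain uniformly Lipschitz parametrisations of the $\NC(P_j)$, converging uniformly to that of $\NC(\Cb)$. By weak continuity of Jacobians,
\begin{equation}\label{eq:continuity}
\int_{\NC(P_j)}\omega\longrightarrow\int_{\NC(\Cb)}\omega\qquad\text{for every continuous $(q+1)$-form $\omega$}.
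\end{equation}

Let $\NC(C)$ be the part of $\NC(\Cb)$ lying above $C$. By Lemma \ref{lem:timelike}, after normalising $y$ and $\eta$, it lies in
\[U=\{(y,\eta)\in V^2\mid Q(y)=Q(\eta)=-1,\ \scal{y}{\eta}=0\}.\]
Limits of points of the $\NC(P_j)$ lie in $\NC(\Cb)$. Hence:
\begin{equation}\label{eq:compact}
\text{above a compact subset of $C$, the $\NC(P_j)$ with $j$ large lie in a compact subset of $U$.}
\end{equation}

\section{The Gau\ss--Bonnet formula}\label{sec:GB}

\subsection{Curvature measures}\label{sec:measures}

Let $P$ be the convex hull of a finite subset of $\Lambda$, and $F$ a face of $P$ of dimension $k\geq2$, possibly $P$ itself. Since $F$ has at least three vertices, its span contains a subspace of signature $(2,1)$. Hence $F^\perp$ \emph{is negative definite}, of dimension $q+2-k$, and $F$ carries a non-degenerate metric induced by $\Hc$. We denote by $\Vol_F$ the corresponding measure. The \emph{external angle} $\alpha(F)\in(0,1]$ is the standard Gaussian measure of the cone $\{\eta\in F^\perp\mid\scal{\eta}{\cdot}\geq0\text{ on }P\}$. Set
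\[\Theta_k(P)=\frac1{\sigma_k}\sum_{\dim F=k}\alpha(F)\Vol_F\qquad(2\leq k\leq q+2).\]
These measures do not depend on the chart, and do not change if $V$ is replaced by $V\oplus\R^{0,1}$.

Define $\SO_0(2,q+1)$-invariant $(q+1)$-forms $\kappa_0,\dots,\kappa_{q+1}$ on $U$ by the following polynomial identity in $(a,b)$:
\[\det\big(y,\eta,(a\,dy+b\,d\eta)X_1,\dots,(a\,dy+b\,d\eta)X_{q+1}\big)=\sum_ka^kb^{q+1-k}\,\kappa_k(X_1,\dots,X_{q+1}).\]

\begin{proposition}\label{prop:measures}
For $2\leq k\leq q+2$ and any exhaustion, the $\Theta_k(P_j)$ converge weakly on $C$ to a non-negative $\Gamma$-invariant measure $\Theta_k$, independent of the exhaustion. We have $\Theta_{q+2}=\Vol/\sigma_{q+2}$. For every compactly supported continuous function $\psi$ on $C$,
\[\int_{\NC(C)}\psi(y)\kappa_0=0,\qquad\int_{\NC(C)}\psi(y)\kappa_k=\sigma_k\sigma_{q+1-k}\int\psi\,d\Theta_k\quad(2\leq k\leq q+1).\]
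\end{proposition}
\begin{proof}
The statement on $\Theta_{q+2}$ is clear. The cycle $\NC(P_j)$ is the union of the products $F\times F^\vee$, where $F$ is a face of dimension $k\leq q+1$ and $F^\vee$ is the $(q+1-k)$-dimensional set of its normals. On such a piece, only $\kappa_k$ can be non-zero. The pieces with $k=0$ lie above $\Lambda$, so they avoid the support of $\psi$.

Let $k\geq2$, and take orthonormal bases $(X_i)$ and $(Y_l)$ tangent to $F$ and to $F^\vee$. The value of $\kappa_k$ on them is $\det(y,\eta,X_i,Y_l)=\pm1$, while their orientation is the sign of $\det(y,L\eta,X_i,LY_l)$. The ratio of these determinants is the determinant of $\mathrm{pr}_{F^\perp}\circ L$ on $F^\perp$. It is positive, because $F^\perp$ is negative definite and $\scal{L\xi}{\xi}=-|L\xi|^2<0$ for $\xi\in F^\perp\setminus0$. So $\kappa_k$ is the positive product volume form of $F\times F^\vee$. As $F^\vee$ has volume $\sigma_{q+1-k}\alpha(F)$, the formulas hold for $P_j$.

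They pass to the limit by \eqref{eq:continuity} and \eqref{eq:compact}. This proves convergence and independence of the exhaustion. Invariance follows, since $(\gamma P_j)$ is an exhaustion for each $\gamma\in\Gamma$.
\end{proof}

From now on, fix a compactly supported continuous function $\psi\geq0$ on $C$ with $\sum_{\gamma\in\Gamma}\psi\circ\gamma=1$.

\begin{definition}
The $k$-th \emph{intrinsic volume} of $\rho$ is $v_k(\rho)=\Theta_k(C/\Gamma)=\int\psi\,d\Theta_k$.
\end{definition}

\subsection{Homology class of the normal cycle}

The unit normal bundle $N^1S=\{(x,\theta)\mid\theta\in N_x,\ |\theta|=1\}$ is a submanifold of $U$. Both $M=\NC(C)/\Gamma$ and $N^1S/\Gamma$ are closed topological manifolds of dimension $q+1$, contained in the smooth manifold $U_\Omega/\Gamma$, where $U_\Omega=\{(y,\eta)\in U\mid y\in\Omega\}$. We use the Vietoris--Begle theorem (see \cite[Section 6.9]{Spa66}): a continuous surjection between closed manifolds, whose fibres are homeomorphic to compact convex sets, induces an isomorphism in integral cohomology.

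\begin{proposition}\label{prop:homology}
The manifolds $M$ and $N^1S/\Gamma$ have isomorphic integral cohomology. The group $\Gamma$ preserves the orientation of $\NC(C)$, and $[M]=\pm[N^1S/\Gamma]$ in $H_{q+1}(U_\Omega/\Gamma,\Z)$.
\end{proposition}
\begin{proof}
Let $(y,\eta)\in\NC(C)$ and $x=p(y)$. If $\eta^N$ vanished, then $\scal{\eta}{y}=0$ would give $\eta\in T_x$, against Lemma \ref{lem:timelike}. So, up to positive factors,
\[y=x+n,\qquad\eta=\theta-sx+a,\qquad\text{with }n\in C_x,\quad(x,\theta)\in N^1S,\quad a\in T_x,\]
and $s=\theta\cdot n=\max_{n'\in C_x}\theta\cdot n'$. Define $G(y,\eta)=(x,\theta)$. This map is continuous, proper and equivariant.

The fibre of $G$ over $(x,\theta)$ is the product of the face $\{n\in C_x\mid\theta\cdot n=s\}$ with the set of $a\in T_x$ such that $\scal{\theta-sx+a}{\cdot}\geq0$ on $\Cb$. The latter set is closed and convex, and it is bounded by Lemma \ref{lem:timelike}. It is non-empty by the M.~Riesz extension theorem. Indeed, $\scal{\theta-sx}{\cdot}$ is non-negative on the intersection of $W_x$ with the cone over $\Cb$, and this cone projects onto $V/W_x$.

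Thus $\NC(C)$ is connected, and $G:M\to N^1S/\Gamma$ is an isomorphism in cohomology. Since $N^1S/\Gamma$ is connected and orientable, so is $M$, and $G$ has degree $\pm1$. In particular $\Gamma$ preserves the orientation of $\NC(C)$.

Finally, consider the pairs
\[\big(x+\tau n,\ \theta+\tau(a-sx)\big),\qquad0\leq\tau\leq1.\]
The two vectors are orthogonal, and the first defines a point of $C$. The second is timelike, since its square is affine in $\tau^2$ and negative at $\tau=0$ and $\tau=1$. After normalisation, we get an equivariant homotopy in $U_\Omega$ from $G$ to the inclusion.
\end{proof}

\subsection{Integration of a closed form}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume that $q$ is odd. Otherwise we replace $V$ by $V\oplus\R^{0,1}$, which does not change the sum. Let $\Phi(t,y,\eta)=\cos t\,y+\sin t\,\eta$, and define an invariant form on $U$ by
\[\beta=\int_0^\pi\iota_{\partial_t}\Phi^*\vol\;dt=\sum_kI_k\,\kappa_k,\qquad I_k=\int_0^\pi\cos^kt\,\sin^{q+1-k}t\,dt.\]
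The map $-\mathrm{Id}$ preserves $\vol$, because $\dim V=q+3$ is even. Hence $d\beta=\Phi_\pi^*\vol-\Phi_0^*\vol=0$.

We have $I_k=0$ for $k$ odd. For $k$ even, the formula $\sigma_{a+b+1}=\sigma_a\sigma_b\int_0^{\pi/2}\cos^at\,\sin^bt\,dt$ gives $I_k=2\sigma_{q+2}/(\sigma_k\sigma_{q+1-k})$. By Proposition \ref{prop:measures},
\begin{equation}\label{eq:betaM}
\int_M\beta=\int_{\NC(C)}\psi(y)\beta=2\sigma_{q+2}\sum_{k\geq2\text{ even}}v_k(\rho).
\end{equation}

On $N^1S$, the derivative of $\theta$ along the horizontal lift of $e\in T_x$ is $-B_\theta e$. So $\beta$ is the product of the natural volume form by
\[\int_0^\pi\big(\cos^2t-\lambda(\theta)^2\sin^2t\big)\sin^{q-1}t\,dt=I_2\big(1-q\,\lambda(\theta)^2\big),\]
where we used $I_0=qI_2$. The mean value of $q\lambda^2$ on the unit sphere of $N_x$ is $1+K$. For the natural orientation, the Gau\ss--Bonnet formula on $S/\Gamma$ then gives
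\begin{equation}\label{eq:betaS}
\int_{N^1S/\Gamma}\beta=\sigma_{q-1}I_2\int_{S/\Gamma}(-K)=\frac{\sigma_{q+2}}{2\pi}\cdot4\pi(g-1)=2\sigma_{q+2}(g-1).
\end{equation}
The integral of a closed form on a Lipschitz cycle depends only on its homology class. By Proposition \ref{prop:homology}, \eqref{eq:betaM} and \eqref{eq:betaS} agree up to sign. Both are non-negative, so they are equal.
\end{proof}

\section{Upper bound on the volume}\label{sec:upper}

If $C$ has empty interior, then $\Vol(\rho)=0$. \emph{From now on we assume that it has non-empty interior}, and we fix an exhaustion $(P_j)$ by polytopes with non-empty interior.

\subsection{Even dimension}

When $q$ is even, $v_{q+2}$ is one of the terms of Theorem \ref{thm:C}. Therefore
\begin{equation}\label{eq:even}
\Vol(\rho)=\sigma_{q+2}\big(g-1-v_2(\rho)-v_4(\rho)-\dots-v_q(\rho)\big)\leq\sigma_{q+2}(g-1).
\end{equation}

\subsection{Odd dimension}

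When $q$ is odd, Theorem \ref{thm:C} gives $v_{q+1}\leq g-1$. Theorem \ref{thm:B} then follows from the next proposition.

\begin{proposition}\label{prop:odd}
We have $v_{q+2}(\rho)<v_{q+1}(\rho)$.
\end{proposition}

Let $P$ be $\Cb$ or one of the $P_j$, and let $z\in\Hc$ be an interior point of $P$. The convex set
\[D_P(z)=\{\eta\in V\mid\scal{\eta}{z}=1,\ \scal{\eta}{\cdot}\geq0\text{ on }P\}\]
is compact. It contains $-z+e$ for every small timelike $e\perp z$, so the maximum $m$ of $-Q$ on it satisfies $m>1$. Define $d_P(z)\in(0,\frac\pi2)$ by $\sin d_P(z)=m^{-1/2}$. Equivalently,
\begin{equation}\label{eq:dist}
\sin d_P(z)=\min\{\scal{\eta}{z}\mid Q(\eta)=-1,\ \scal{\eta}{\cdot}\geq0\text{ on }P\}.
\end{equation}

\begin{lemma}[nearest facet]\label{lem:facet}
Let $P=P_j$, let $d=d_P(z)$, and let $\hat\eta$ attain the minimum \eqref{eq:dist}. Then $\hat\eta$ is the unit normal of a facet $F$ of $P$, and $z=\cos d\;y-\sin d\;\hat\eta$ for some $y\in F\cap\Hc$.
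\end{lemma}
\begin{proof}
The vector $\eta=\sqrt m\,\hat\eta$ maximises $-Q$ on $D_P(z)$. Let $F$ be the face $P\cap\eta^\perp$, which could a priori be empty. For $e\in F^\perp\cap z^\perp$ and small $|s|$, we have $\eta+se\in D_P(z)$, hence $Q(e)\geq0$. So $F^\perp$ contains no negative definite plane.

If $F$ had at most two vertices, $F^\perp$ would contain the orthogonal of three points of $\Lambda$, which is negative definite of dimension $q\geq2$. So $F$ has at least three vertices, and $F^\perp$ is negative definite. It is therefore a line, and $F$ is a facet.

The Lagrange conditions for linear constraints read $\eta=y'+\mu z$, where $y'$ is a non-negative combination of vertices of $F$. Pairing with $\eta$ gives $\mu=-m$. Thus $z=y'/m-\sin d\;\hat\eta$, and $Q(y'/m)=-\cos^2d$.
\end{proof}

This lemma fails for $q=1$, where $F$ can be an edge.

\begin{proof}[Proof of Proposition \ref{prop:odd}]
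Let $d=d_{\Cb}$. Formula \eqref{eq:dist} extends $d$ by $0$ on $\partial C$, by Lemma \ref{lem:timelike}. This extension is upper semi-continuous and $\Gamma$-invariant, so there is $d_0<\frac\pi2$ with $d<d_0$ on $C$.

The right-hand side of \eqref{eq:dist} is concave and homogeneous in $z$. It is therefore differentiable at almost every $z\in C$, and at such a point the minimiser $\hat\eta(z)$ is unique. Set
\[y(z)=\frac{z+\sin d(z)\,\hat\eta(z)}{\cos d(z)}.\]
Let $y_j(z)$ be a measurable choice of the point given by Lemma \ref{lem:facet} for $P_j$. The compact sets $D_{P_j}(z)$ decrease to $D_{\Cb}(z)$. Hence $d_{P_j}(z)\to d(z)$ and $y_j(z)\to y(z)$ almost everywhere, and in particular $y(z)\in C$. The map $z\mapsto y(z)$ is equivariant, so $\Vol(\rho)=\int_C\psi(y(z))\,d\Vol(z)$.

For a facet $F$ with unit normal $\hat\eta$, the map $(y,t)\mapsto\cos t\,y-\sin t\,\hat\eta$ has Jacobian $\cos^{q+1}t$, and $\alpha(F)=\frac12$. Fatou's lemma gives
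\begin{align*}
\Vol(\rho)&\leq\liminf_j\int_{\{d_{P_j}<d_0\}}\psi(y_j(z))\,d\Vol(z)\\
&\leq\Big(\int_0^{d_0}\cos^{q+1}t\,dt\Big)\lim_j\sum_{F\text{ facet of }P_j}\int\psi\,d\Vol_F
=2\sigma_{q+1}\Big(\int_0^{d_0}\cos^{q+1}t\,dt\Big)v_{q+1}(\rho).
\end{align*}
We conclude since $\Vol(\rho)>0$ and $2\sigma_{q+1}\int_0^{\pi/2}\cos^{q+1}t\,dt=\sigma_{q+2}$.
\end{proof}

\section{Case of equality}\label{sec:equality}

In this section $q$ is even. By \eqref{eq:even}, it remains to understand when $\Theta_q$ vanishes.

\subsection{Comparison with Euclidean curvature}

A \emph{ridge} of $P_j$ is a face $T$ of dimension $q$. Let $\vartheta(T)$ be its exterior dihedral angle in the Euclidean space $A$. Let $\delta(T)$ be the absolute value of the determinant of $Q$ in a Euclidean orthonormal basis of $\Span T$. This is a continuous function of $\Span T$, which vanishes exactly on degenerate subspaces. We write $\HM^q$ for the Euclidean Hausdorff measure.

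\begin{lemma}\label{lem:ridge}
On each compact subset of $C$ and for $j$ large, the measures $\Theta_q(P_j)$ and $\sum_T\delta(T)\vartheta(T)\HM^q|_T$ are comparable, with constants independent of $j$.
\end{lemma}
\begin{proof}
At $y\in T\subset A$, the density of $\Vol_T$ with respect to $\HM^q$ is
\[\sqrt{\delta(T)}\ \operatorname{dist}(0,\operatorname{aff}T)\ |Q(y)|^{-(q+1)/2},\]
which is comparable to $\sqrt{\delta(T)}$. The matrix of $Q$ is orthogonal, so its complementary principal minors have equal absolute values. The determinant of $Q$ on $T^\perp$ is therefore also $\delta(T)$. At a Euclidean unit vector $\eta\in T^\perp$, the angle element of $-Q$ is thus $\sqrt{\delta(T)}/|Q(\eta)|$ times the Euclidean one. By \eqref{eq:compact}, $|Q(\eta)|$ is bounded away from $0$ on the normals of $T$. Finally, $L$ has bounded distortion on $y^\perp$ and sends these normals to the Euclidean ones. Hence $\alpha(T)$ is comparable to $\sqrt{\delta(T)}\,\vartheta(T)$.
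\end{proof}

We shall also use a local form of this lemma. Near a point of $\partial C$, in suitable affine coordinates, $\partial\Cb$ is the graph of a convex function $w$ on an open subset of $\R^{q+1}$. For $j$ large, $\partial P_j$ is the graph of a piecewise affine convex function $w_j$. The $w_j$ are uniformly Lipschitz and converge uniformly to $w$. Let $T'$ be the projection of a ridge $T$ to $\R^{q+1}$, let $n_T$ be a unit normal of $T'$, and let $a_T$ be the norm of the jump of $\nabla w_j$ across $T'$. In the sense of distributions,
\begin{equation}\label{eq:D2}
D^2w_j=\sum_Ta_T\;n_T\otimes n_T\;\HM^q|_{T'}.
\end{equation}
Since slopes are bounded, $a_T$ is comparable to $\vartheta(T)$. Lemma \ref{lem:ridge} gives:
\begin{equation}\label{eq:vanish}
\text{if }\Theta_q=0,\text{ then the mass of }\sum_T\delta(T)\,a_T\,\HM^q|_{T'}\text{ tends locally to }0.
\end{equation}

\subsection{Strict inequality in higher dimension}

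\begin{proof}[End of the proof of Theorem \ref{thm:B}]
It remains to exclude $\Theta_q=0$ when $q\geq4$ is even. Suppose that $\Theta_q=0$. The union $Z$ of the chords is compact. It has Hausdorff dimension at most $3$, because $\Lambda$ is a Lipschitz curve.

Let $B$ be a compact neighbourhood of a point of $\partial\Cb\setminus Z$, disjoint from $Z$. We claim that $\delta$ is bounded away from $0$ on the ridges meeting $B$. Indeed, from any sequence of such ridges, extract a subsequence whose vertex sets converge to a set $X\subset\Lambda$ and whose spans converge to a subspace $E\supset X$. The convex hull of $X$ meets $B$, so $X$ has at least three points. Then $E$ contains a subspace of signature $(2,1)$, and is non-degenerate.

By \eqref{eq:D2} and \eqref{eq:vanish}, the convex function $w$ is harmonic, hence affine. So $\partial\Cb\setminus Z$ is locally contained in hyperplanes. But $\partial\Cb$ is a sphere of dimension $q+1\geq5$, in which $Z$ has codimension at least $2$. The complement of $Z$ is thus connected and dense. It follows that $\partial\Cb$ lies in a hyperplane, which is absurd.
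\end{proof}

\subsection{Volume of Hitchin representations}

We now assume $q=2$. Let $\rho$ be a Hitchin representation. By Labourie \cite[Theorem 1.4]{Lab06}, $\Lambda$ is a hyperconvex Frenet curve. In particular:
\begin{itemize}
\item any five distinct points of $\Lambda$ span $V$;
\item when two distinct points of $\Lambda$ tend to $v$, their span tends to a plane $\xi^2(v)$, which depends continuously and equivariantly on $v$.
\end{itemize}
At the attracting point of $\gamma\in\Gamma$, the plane $\xi^2$ is spanned by the eigenvectors of $\rho(\gamma)$ whose eigenvalues have modulus greater than $1$. It is therefore totally isotropic. By density, every $\xi^2(v)$ is totally isotropic.

\begin{proposition}\label{prop:hitchin}
If $\rho$ is Hitchin, then $\Theta_2=0$.
\end{proposition}
\begin{proof}
By hyperconvexity, the ridges of $P_j$ are triangles. Each ridge $T$ has two vertices which are consecutive on $\Lambda$ (this is Gale's evenness argument). Otherwise, take an affine function which vanishes on $T$ and is positive at the other vertices, and subtract a small positive constant. The result changes sign at least six times on $\Lambda$, so a hyperplane contains six points of $\Lambda$, which is impossible.

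Hence, as $j\to\infty$, every limit of spans of ridges is a $3$-dimensional space containing a totally isotropic plane. Such a space is degenerate, so $\max_T\delta(T)\to0$. On the other hand, $\frac1{2\pi}\sum_T\vartheta(T)\HM^2(T)$ is the second Euclidean intrinsic volume of $P_j$, which is at most that of $\Cb$. Lemma \ref{lem:ridge} concludes the proof.
\end{proof}

\begin{remark}
The value $\frac{8\pi^2}{3}(g-1)$ can be checked directly when $\rho$ factors through the irreducible representation of $\mathrm{PSL}(2,\R)$. In that case $K=-\frac13$, so $S/\Gamma$ has area $12\pi(g-1)$, and $\lambda(\theta)^2=\frac13$ for every unit normal $\theta$. The slices $p^{-1}(x)$ are spherical discs of radius $\frac\pi6$. The volume per unit area is thus $2\pi\int_0^{\pi/6}(\cos^2t-\frac13\sin^2t)\sin t\,dt=\frac{2\pi}{9}$.
\end{remark}

\subsection{Rigidity}\label{sec:converse}

Conversely, we assume that $q=2$ and $\Theta_2=0$, and we prove that $\rho$ is Hitchin.

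\begin{lemma}[propagation of flatness]\label{lem:wave}
Let $H$ be a supporting hyperplane of $\Cb$, and let $y$ be an interior point of a triangle $T_0$ with vertices in $\Lambda\cap H$. Then $\partial\Cb$ coincides with $H$ near $y$.
\end{lemma}
\begin{proof}
Choose affine coordinates $(u,t,r)\in\R^2\times\R\times\R$ centred at $y$, such that $H=\{r=0\}$, $T_0\subset\{t=r=0\}$, and the positive $r$-axis meets the interior of $\Cb$. Near $y$, the boundary $\partial\Cb$ is the graph $r=w(u,t)$ of a convex function, with $w\geq0$ and $w(u,0)=0$.

Every subgradient of $w$ at $0$ has zero $u$-component. Given $\varepsilon>0$, there is therefore a neighbourhood $O$ of $0$, of diameter less than $\varepsilon$, on which the subgradients of $w_j$ have $u$-component of norm at most $\varepsilon$ for $j$ large. Let $T$ be a ridge such that $T'$ meets $O$, and write $n_T=(n_u,n_t)$. If $|n_u|\leq\varepsilon|n_t|$, the affine plane of $T$ is $O(\varepsilon)$-close to that of $T_0$. Since $\delta(T_0)>0$, we can fix $\varepsilon$ so that $\delta(T)\geq c>0$ in this case. In all cases, we then have
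\[\delta(T)\geq c\,\big(n_t^2-\varepsilon^{-2}|n_u|^2\big).\]
By \eqref{eq:D2} and \eqref{eq:vanish}, the operator $\square=\partial_t^2-\varepsilon^{-2}\Delta_u$ satisfies $\square w\leq0$ on $O$, in the sense of distributions.

Let $s=\max(R^2-|u|^2-|t|,0)$, where $R\leq\varepsilon/4$ is so small that $s$ has compact support in $O$. The distribution $\square(s^3)$ is the sum of a measure carried by $\{t=0\}$ and of the function
\[6s-\varepsilon^{-2}\big(24|u|^2s-12s^2\big)\geq4s.\]
Test the inequality $\square w\leq0$ against mollifications of $s^3$, and pass to the limit. Since $w$ is continuous, non-negative and zero on $\{t=0\}$, we get $\int ws\leq0$. So $w$ vanishes near $0$.
\end{proof}

\begin{lemma}\label{lem:chords}
Every supporting hyperplane $H$ of $\Cb$ meets $\Lambda$ in at most two points.
\end{lemma}
\begin{proof}
We first show that $X=\Lambda\cap H$ is totally disconnected. Otherwise it contains an open arc, and this arc contains the attracting point of some $\gamma\in\Gamma$. Any five points of $\Lambda$ other than the repelling point are sent into the arc by a power of $\gamma$, so they are linearly dependent. This is impossible, as $\Lambda$ spans $V$.

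Suppose that $X$ has at least three points, and let $F=\Cb\cap H$ be its convex hull. By Lemma \ref{lem:wave}, every open triangle with vertices in $X$ lies in the interior of $F$ relative to $H$. So $F$ has dimension $3$, and no supporting plane of $F$ in $H$ contains three points of $X$. Each point of $\partial F\setminus X$ thus lies on a unique chord with endpoints in $X$. By compactness, these endpoints depend continuously on the point. As $X$ is totally disconnected, they are locally constant. A non-empty open subset of the surface $\partial F$ then lies in a single chord, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:even}, we have $\Vol(\rho)=\frac{8\pi^2}{3}(g-1-v_2(\rho))$. This proves the inequality. If $\rho$ is Hitchin, equality holds by Proposition \ref{prop:hitchin}. Conversely, suppose that equality holds, so that $\Theta_2=0$.

Let $\mathcal G$ be the connected $3$-manifold of pairs consisting of a chord and one of its interior points. The group $\Gamma$ acts freely and properly on $\mathcal G$. By Lemma \ref{lem:chords}, each point of $\partial C$ lies on a unique chord, which depends continuously on it. We obtain a continuous injection of the closed $3$-manifold $\partial C/\Gamma$ into $\mathcal G/\Gamma$. By invariance of domain, it is a homeomorphism.

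Choose a hyperbolic metric on $\Sigma$. Both $\mathcal G$ and the projectivised tangent bundle $\mathbb P(T\widetilde\Sigma)$ are equivariant bundles of open intervals over the space of unordered pairs of distinct points of $\partial\Gamma$. The quotient of their fibre product by $\Gamma$ is a bundle of intervals over both $\mathcal G/\Gamma$ and $\mathbb P(T\Sigma)$. So $\partial C/\Gamma$ is homotopy equivalent to $\mathbb P(T\Sigma)$, a circle bundle of Euler number $\pm(4g-4)$.

The projection $M\to\partial C/\Gamma$ has fibres homeomorphic to compact convex sets. The Vietoris--Begle theorem and Proposition \ref{prop:homology} give
\[H^2(N^1S/\Gamma,\Z)\cong H^2(M,\Z)\cong H^2(\mathbb P(T\Sigma),\Z)\cong\Z^{2g}\oplus\Z/(4g-4)\Z.\]
By the Gysin sequence, the normal bundle of $S/\Gamma$ has Euler number $\pm(4g-4)$.

Recall that we may have replaced the original group by a subgroup of index $2$. In that case, an element $\gamma$ outside this subgroup acts on the lifted surface by $-\rho(\gamma)$, which has determinant $-1$. It preserves the orientation of the surface and reverses that of the normal bundle, so the Euler number above would be zero. Hence no replacement took place, and $\rho$ is Hitchin by Theorem \ref{thm:known}(5).
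\end{proof}

\end{document}
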